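\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\D}{\mathbb D}
\newcommand{\cD}{\overline{\mathbb D}}
\newcommand{\T}{\mathbb T}
\newcommand{\Dm}{\mathcal D(\mu)}
\newcommand{\E}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}

\title{A Nevanlinna characteristic for weighted Dirichlet spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a Nevanlinna characteristic for every superharmonically weighted
Dirichlet space. It is computed from the spherical derivative by an explicit
recursion, and it is finite exactly for the quotients of multipliers. It also
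determines the Smirnov class, the cyclic vectors, the inclusions between
invariant subspaces with outer generators, and the weak product norm.
\end{abstract}

\maketitle

\section{Introduction}

Let $\mu$ be a finite positive Borel measure on the closed unit disk $\cD$.
For $f\in H^2$ and $\zeta\in\cD$, put $D_\zeta(f)=\|g\|_{H^2}^2$ if
$f=c+(z-\zeta)g$ with $g\in H^2$ and $c$ constant. In this case we write
$c=f(\zeta)$; if there is no such $g$, put $D_\zeta(f)=\infty$. The space
$\Dm$ consists of the functions for which
\[
 \|f\|^2=\|f\|_{H^2}^2+\int D_\zeta(f)\,d\mu(\zeta)
\]
is finite. Rescaling $\mu$ does not change the space, so we always assume
$\mu(\cD)\le1$.

Write $m$ for normalized arc length on $\T$ and $dA$ for normalized area on
$\D$. The spaces $\Dm$, introduced by Richter \cite{R} and Aleman \cite{A}, are
those defined by $\int|f'|^2\omega\,dA<\infty$ with $\omega$ positive and
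superharmonic. The choice $\mu=0$ gives $H^2$, and $\mu=m$ gives the Dirichlet
space. All of them are complete Pick spaces \cite{Sh}.

Aleman, Hartz, McCarthy and Richter \cite{Hp} attached to such a space a scale
$\cH^p$, $1\le p<\infty$, beginning with the weak product $\cH^1=\Dm\odot\Dm$.
They asked how to continue it below $p=1$, and how to describe it function
theoretically. At the bottom of the classical scale lie the Smirnov and
Nevanlinna classes, and it is there that zeros and cyclicity are decided. Their
analogues are
\begin{align*}
 N(\mu)&=\{f/g: f,g\in\Dm,\ g\not\equiv0\},\\
 N^+(\mu)&=\{f/g: f,g\in\Dm,\ g \text{ cyclic}\}.
\end{align*}
Here $g$ is cyclic if the closure $[g]$ of its polynomial multiples is $\Dm$.
Every function in $\Dm$ is a multiplier divided by a cyclic multiplier
\cite{Sm}, so one may equally require $f$ and $g$ to be multipliers.

For $h$ meromorphic in $\D$, let
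\[
 d\kappa_h=(1-|z|^2)\,\frac{|h'|^2}{(1+|h|^2)^2}\,dA .
\]
Nevanlinna's theorem, in the form of Ahlfors and Shimizu, says that $h\in N(0)$
if and only if $\kappa_h$ has finite mass \cite{Ha}. We shall find the quantity
that replaces total mass for an arbitrary $\mu$.

The letters $I,J,L$ denote half-open dyadic arcs of $\T$. We write $|I|=m(I)$
and $\hat I$ for the parent of $I$, and $I\sim J$ if $I$ and $J$ have the same
length and are equal or adjacent. Put
\[
 Q_I=\{r\eta:\eta\in I,\ 1-|I|\le r\le1\},\quad
 E_I=Q_I\setminus\bigcup_{\hat J=I}Q_J,\quad
 Q_I^*=\bigcup_{J\sim I}Q_J .
\]
Let $w_\T=W_\T=1$, and for $I\ne\T$ let
\[
 w_I=\frac{\mu(Q_I^*)}{|I|^2},\qquad W_I=\sum_{J\supseteq I}w_J,\qquad
 \lambda_I=\frac{W_I}{W_{\hat I}} .
\]
As $w_I\le4w_{\hat I}$, we have $1\le\lambda_I\le5$. Given a finite positive
measure $\sigma$ on $\cD$ and an integer $N$, start from $b_I=\sigma(Q_I)$ for
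$|I|=2^{-N}$, and define $b_I$ on longer arcs by
\begin{equation}\label{rec}
 b_I=\sigma(E_I)+\sum_{\hat J=I}
 \Big(b_J+(\lambda_J-1)\frac{|J|\,b_J}{|J|+b_J}\Big).
\end{equation}
Each summand is an increasing function of $b_J$ and is at least $b_J$. Hence
$b_\T$ increases with $N$ and with $\sigma$. Let $\beta_\mu(\sigma)$ be its
limit as $N\to\infty$, and let $\beta_\mu(\sigma)=\infty$ if $\sigma$ is
infinite. Then $\beta_\mu(\sigma)\ge\sigma(\cD)$, with equality for $\mu=0$.
The \emph{characteristic} of $h$ is
\[
 T_\mu(h)=\beta_\mu(\kappa_h).
\]
The principal theorem reads as follows.

\medskip
{\bf Theorem \ref{main}.}
{\em Let $h$ be meromorphic in $\D$, and let $0\not\equiv f\in\Dm$.
\begin{enumerate}[label=\normalfont{(\alph*)}]
\item $h\in N(\mu)$ if and only if $T_\mu(h)<\infty$.
\item $h\in N^+(\mu)$ if and only if $T_\mu(\eps h)\to0$ as $\eps\to0$.
\item $f$ is cyclic if and only if $T_\mu(f/\eps)\to0$ as $\eps\to0$.
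\end{enumerate}}
\medskip

It rests on a two-sided estimate for vector-valued inner functions, Theorem
\ref{inner}, whose scalar case gives the zero sets and inner factors of every
$\Dm$. Theorem \ref{lattice} decides, for outer $f$ and $g$, whether $g\in[f]$.
It uses the characteristic of the measure $|g|^2\mu$, so general measures enter
even for the classical Dirichlet space. Theorem \ref{weak} recovers the norm of
$\cH^1$ from the characteristic. All constants implied by $\lesssim$ and
$\approx$ are absolute; in particular they do not depend on $\mu$.

We know of no published function theoretic description of $N(m)$ or $N^+(m)$.
The Smirnov class of a complete Pick space was studied in \cite{Sm} and applied
to cyclicity in \cite{APRSS}. The criterion for cyclicity in the Dirichlet space
proposed by Brown and Shields \cite{BS} was recently disproved by Chen, Fang and
Guo \cite{CFG}; for sufficient conditions with superharmonic weights see
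\cite{BEEH}. The study of zero sets goes back to Carleson \cite{C52} and Shapiro
and Shields \cite{SS}, and inner factors are treated by Hartz and Richter
\cite{HR}. Borichev, El-Fallah and Kellay \cite{BEK} characterize the zero sets
of the Dirichlet space through reproducing kernels of auxiliary spaces that
depend on the sequence.

Two ingredients of the method are borrowed. The function $K$ of Section
\ref{secb} is the integrand in the formula of Richter and Sundberg \cite{RS},
which refines one of Carleson \cite{C60}. Dyadic models of Dirichlet spaces were
developed by Arcozzi, Rochberg and Sawyer \cite{ARS}, and \eqref{rec} is a
relative of the recursion for the capacity of a tree \cite{Ly}.

Section \ref{secb} contains preliminaries, Section \ref{secc} the estimate for
inner functions, and Section \ref{secd} its consequences. Section \ref{sece}
records what we leave undecided.

\section{Local Dirichlet Integrals}\label{secb}

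Let $\E$ be a separable Hilbert space with norm $|\cdot|$. The definitions of
$D_\zeta(F)$ and $\|F\|$ make sense for $F\in H^2(\E)$. We call
$\Theta\in H^\infty(\E)$ \emph{inner} if $|\Theta|=1$ a.e.\ on $\T$. Every
nonzero $F\in H^2(\E)$ is a scalar outer function times an inner function.
We write $P$ for the Poisson integral and $F_r(z)=F(rz)$, and we agree that
$0\cdot\infty=0$. The first two lemmas are known for scalar functions
\cite{RS,A}.

\begin{lemma}\label{basic}
Let $F\in H^2(\E)$, $f\in H^2$, $\phi\in H^\infty$ and $\zeta\in\cD$.
\begin{enumerate}[label=\normalfont{(\alph*)}]
\item If $|\zeta|<1$, then
 $(1-|\zeta|^2)D_\zeta(F)=P[|F|^2](\zeta)-|F(\zeta)|^2$.
\item $D_\zeta(F_r)\le D_{r\zeta}(F)\le4D_\zeta(F)$ for $r<1$, and
 $D_{r\zeta}(F)\to D_\zeta(F)$ as $r\to1$.
\item If $D_\zeta(f)<\infty$, then each of $D_\zeta(\phi f)^{1/2}$ and
 $|f(\zeta)|D_\zeta(\phi)^{1/2}$ is at most the other plus
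 $\|\phi\|_\infty D_\zeta(f)^{1/2}$.
\item If $\Theta$ is inner, then
 $D_\zeta(f\Theta)=D_\zeta(f)+|f(\zeta)|^2D_\zeta(\Theta)$, the right side being
 infinite if $D_\zeta(f)$ is.
\end{enumerate}
\end{lemma}

\begin{proof}
Both sides of (a) equal $P[|F-F(\zeta)|^2](\zeta)$.

(b) For $a\in\D$, the operator $X_aF=(F-F(a))/(z-a)$ has norm at most
$(1-|a|)^{-1}$ on $H^2(\E)$. The first inequality follows from
$F_r=F(r\zeta)+r(z-\zeta)(X_{r\zeta}F)_r$. If $F=c+(z-\zeta)G$, then
\[
 X_{r\zeta}F=G-(1-r)\zeta X_{r\zeta}G .
\]
The operators $(1-r)\zeta X_{r\zeta}$ are contractions that tend to $0$ on
polynomials, hence strongly. This proves the rest of (b) when
$D_\zeta(F)<\infty$. If $\liminf D_{r\zeta}(F)<\infty$, a weak limit point $G$ of
$X_{r\zeta}F$ satisfies $F=c+(z-\zeta)G$, so $D_\zeta(F)<\infty$.

(c) Write $f=f(\zeta)+(z-\zeta)g$ and apply the triangle inequality for
$D_\zeta^{1/2}$ to $\phi f=f(\zeta)\phi+(z-\zeta)\phi g$.

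(d) For $|\zeta|<1$ this follows from (a). For $|\zeta|=1$ pass to the limit
using (b). If $D_\zeta(f)<\infty$, then $|f(r\zeta)-f(\zeta)|^2=o(1-r)$, while
$D_{r\zeta}(\Theta)\le(1-r)^{-1}$. This covers the case $f(\zeta)=0$.
\end{proof}

\begin{lemma}\label{compare}
If $f,g\in\Dm$ and $|g|\le C|f|$ in $\D$, then $g\in[f]$. Moreover, $[1]=\Dm$.
\end{lemma}

\begin{proof}
Since $|f(\zeta)|\le|f(0)|+D_\zeta(f)^{1/2}$, we have $f\in L^2(\mu)$. Also
$D_\zeta(\phi)\le\|\phi'\|_\infty^2$. So Lemma \ref{basic}(c) and Taylor
approximation show that $\phi f\in[f]$ if $\phi$ is analytic on $\cD$. Now let
$g=\phi f$ with $|\phi|\le C$. By Lemma \ref{basic}(b) and (c),
\[
 D_\zeta(\phi_rf)^{1/2}\le3C\,D_\zeta(f)^{1/2}+2D_\zeta(g)^{1/2}.
\]
Thus $\phi_rf$ is bounded in $[f]$ and tends weakly to $g$. Likewise, for any
$g\in\Dm$ the functions $g_r\in[1]$ tend weakly to $g$.
\end{proof}

Let $0\not\equiv F\in H^2(\E)$. The function $P[\log|F|^2]-\log|F|^2$ is
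nonnegative and superharmonic, so
\begin{equation}\label{riesz}
 P[\log|F|^2](\zeta)-\log|F(\zeta)|^2
 =\int_\D\log\Big|\frac{1-\bar z\zeta}{\zeta-z}\Big|^2d\nu(z)+P[\nu'](\zeta),
\end{equation}
where $\nu=\frac1{2\pi}\Delta\log|F|$ and $\nu'$ is a positive measure on $\T$.
Define
\[
 \sigma_F=(1-|z|^2)\,\nu+\nu' .
\]
This measure depends only on the inner factor of $F$, and $\nu'$ is singular.
For scalar $F$, the measure $\nu$ counts the zeros and $\nu'$ is twice the
measure of the singular inner factor. If $\Theta$ is inner and
$0\not\equiv f\in H^2$, then $\sigma_{f\Theta}=\sigma_f+\sigma_\Theta$. Since
$\log(1/x)\ge1-x$,
\begin{equation}\label{green}
 P[\log|F|^2](\zeta)-\log|F(\zeta)|^2
 \ge(1-|\zeta|^2)\int\frac{d\sigma_F(z)}{|1-\bar z\zeta|^2}.
\end{equation}
For $v,c>0$ put
\[
 K(v,c)=v-c-c\log(v/c)\ge0,\qquad K(v,0)=v .
\]

\begin{lemma}\label{three}
Let $\zeta\in\D$.
\begin{enumerate}[label=\normalfont{(\alph*)}]
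\item If $0\not\equiv F\in H^2(\E)$, $c=|F(\zeta)|^2$ and
 $\rho=K(|F|^2,c)\,m+c\,\sigma_F$, then
 $D_\zeta(F)\ge\int|1-\bar z\zeta|^{-2}\,d\rho(z)$.
\item If $\varphi\in H^2$ is outer and $c>0$, then
 $(1-|\zeta|^2)D_\zeta(\varphi)\le P[K(|\varphi|^2,c)](\zeta)$.
\item If $\Theta$ is inner, then
 $D_\zeta(\Theta)\le6\int|1-\bar z\zeta|^{-2}\,d\sigma_\Theta(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use Lemma \ref{basic}(a) throughout. Part (a) is clear if $c=0$. Otherwise it
follows from \eqref{green} and
\[
 P[|F|^2](\zeta)-c=P[K(|F|^2,c)](\zeta)+c\big(P[\log|F|^2](\zeta)-\log c\big).
\]
In (b), the right side minus the left side is $K(|\varphi(\zeta)|^2,c)$.

For (c), note that $1-|\Theta|$ is the infimum of the nonnegative harmonic
functions $1-\operatorname{Re}\langle\Theta,e\rangle$, $|e|=1$. By Harnack's
inequality, if $\zeta'$ is at pseudohyperbolic distance $1/2$ from $\zeta$, then
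\[
 1-|\Theta(\zeta)|^2\le6(1-|\Theta(\zeta')|)\le3\log|\Theta(\zeta')|^{-2}.
\]
Average over such $\zeta'$ with respect to harmonic measure at $\zeta$, and use
\eqref{riesz}. The average of $P[\nu']$ is $P[\nu'](\zeta)$. With
$x=|(\zeta-z)/(1-\bar z\zeta)|^2$, the average of the logarithmic kernel is
$\min(\log4,\log(1/x))\le2(1-x)$. This gives (c).
\end{proof}

Finally, for $z,\zeta\in\cD$,
\begin{equation}\label{geom}
 \sum_{I:\ z\in Q_I,\ \zeta\in Q_I^*}|I|^{-2}\approx|1-\bar z\zeta|^{-2}.
\end{equation}
Indeed, the arcs in the sum form a chain starting at $\T$, and each satisfies
$|1-\bar z\zeta|\lesssim|I|$. If there is a smallest one, then $1-|z|$,
$1-|\zeta|$ or the normalized angle between $z$ and $\zeta$ is at least half its
length. If not, both sides are infinite.

\section{Inner Functions}\label{secc}

We first show that a function of finite norm produces a supersolution of
\eqref{rec}.

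\begin{proposition}\label{lower}
If $F\not\equiv0$ and $\|F\|<\infty$, then $\beta_\mu(\sigma_F)<\infty$. If
$F(0)\ne0$, then
\[
 \beta_\mu(\sigma_F)\lesssim\log\frac{\|F\|^2}{|F(0)|^2}.
\]
\end{proposition}

\begin{proof}
Write $\sigma=\sigma_F$, let $v_I$ be the mean of $|F|^2$ over $I$, and put
\[
 G_I=\exp\Big(\frac1{|I|}\int_I\log|F|^2\,dm-\frac{\sigma(Q_I)}{|I|}\Big),
 \qquad \Delta_I=v_I-G_I .
\]
Jensen's inequality gives $v_I\ge e^{\sigma(Q_I)/|I|}G_I$, so $\Delta_I\ge0$.
For $\zeta\in\D$, the measure $\rho$ of Lemma \ref{three}(a) satisfies
\[
 \rho(Q_I)=|I|\big(\Delta_I+K(G_I,c)\big)\ge|I|\Delta_I .
\]
Hence \eqref{geom} gives
$\sum_{I:\,\zeta\in Q_I^*}|I|^{-1}\Delta_I\lesssim D_\zeta(F)$. This persists for
$\zeta\in\T$, by Lemma \ref{basic}(b) applied to finite partial sums.
Integrating, we obtain
\begin{equation}\label{energy}
 \sum_{I\ne\T}w_I|I|\Delta_I\lesssim\int D_\zeta(F)\,d\mu(\zeta).
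\end{equation}

Define finite numbers $x_I\ge e^{\sigma(Q_I)/|I|}$ by
\[
 W_IG_Ix_I=W_Iv_I+\frac1{|I|}\sum_{J\subsetneq I}w_J|J|\Delta_J .
\]
The right side is the average, over the two children $J$ of $I$, of
\[
 W_Iv_J+w_J\Delta_J+\frac1{|J|}\sum_{L\subsetneq J}w_L|L|\Delta_L
 =W_JG_Jx_J-w_JG_J .
\]
Therefore $G_Ix_I=\frac12\sum_{\hat J=I}G_J\big(1+\lambda_J(x_J-1)\big)$. The
geometric mean of the two numbers $G_J$ is $e^{\sigma(E_I)/|I|}G_I$, so the
arithmetic-geometric mean inequality yields
\[
 |I|\log x_I\ge\sigma(E_I)+\sum_{\hat J=I}|J|\log\big(1+\lambda_J(x_J-1)\big).
\]
For $y\ge0$ and $1\le\lambda\le5$, the inequalities $1-e^{-y}\ge y/(1+y)$ and
$\log(1+s)\ge s/(1+s)$ give
\[
 \log\big(1+\lambda(e^y-1)\big)=y+\log\big(1+(\lambda-1)(1-e^{-y})\big)
 \ge y+\frac{(\lambda-1)y}{1+5y}.
\]
Thus the numbers $5|I|\log x_I$ satisfy \eqref{rec} with $\ge$ in place of
equality, and they dominate $\sigma(Q_I)$. By induction from generation $N$ they
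dominate the $b_I$, for every $N$. So $\beta_\mu(\sigma)\le5\log x_\T<\infty$.

By \eqref{green} at the origin, $G_\T\ge|F(0)|^2$. If $R=\|F\|^2/|F(0)|^2$, then
\eqref{energy} gives $x_\T\le1+C(R-1)\le R^C$ for an absolute $C\ge1$.
\end{proof}

For the converse, fix $\sigma$ with $\beta=\beta_\mu(\sigma)<\infty$. From now on
$b_I$ denotes the limit as $N\to\infty$ of the numbers in \eqref{rec}. These
limits satisfy \eqref{rec} for all $I$, and $\sigma(Q_I)\le b_I\le b_\T=\beta$.
Put $y_I=b_I/|I|$. Let $a_\T=0$ and $r_\T=1$, and for $I\ne\T$ let
\[
 a_I=\frac{(\lambda_I-1)y_I}{1+y_I},\qquad r_I=\frac{\lambda_I+y_I}{1+y_I}.
\]
Then $\lambda_I=r_I+a_I$, $r_I\ge1$ and $a_I\le4\min(1,y_I)$. The summand in
\eqref{rec} equals $b_J+|J|a_J=r_Jb_J$, and therefore
\begin{equation}\label{mass}
 \sum_{J\subsetneq I}|J|a_J\le b_I .
\end{equation}
Let $A_I=\sum_{J\supseteq I}a_J$, and let $I^+$ be the dyadic arc of length
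$\min(4|I|,1)$ that contains $I$. The function $\Psi(y)=y^2/(1+y)$ is increasing
and satisfies $\Psi(2y)\le4\Psi(y)$ and $\Psi(y)\approx e^{-y}-1+y$.

\begin{lemma}\label{sums}
We have
\[
 \sum_Iw_{I^+}|I|\Psi(y_I)e^{-2A_I}\lesssim\beta
 \qquad\text{and}\qquad
 \sum_Iw_I\,\sigma(Q_I)e^{-2A_I}\le2\beta .
\]
\end{lemma}

\begin{proof}
Let $R_I=\prod_{J\supseteq I}r_J$. Then \eqref{rec} becomes
\begin{equation}\label{flow}
 R_Ib_I=R_I\sigma(E_I)+\sum_{\hat J=I}R_Jb_J .
\end{equation}
Hence $R_Ib_Ie^{-A_I}\ge\sum_{\hat J=I}(1+a_J)R_Jb_Je^{-A_J}$. Summing over the
generations gives
\begin{equation}\label{gain}
 \sum_Ia_IR_Ib_Ie^{-A_I}\le\beta .
\end{equation}
Since $\lambda_J\le r_Je^{a_J}$, we have $W_I\le R_Ie^{A_I}$. For $I\ne\T$,
\begin{equation}\label{wI}
 w_Ie^{-A_I}=(\lambda_I-1)W_{\hat I}\,e^{-A_I}\le(\lambda_I-1)R_{\hat I}.
\end{equation}
So $w_I|I|\Psi(y_I)e^{-2A_I}\le a_IR_Ib_Ie^{-A_I}$. The corresponding term for
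$I=\T$ is $\Psi(\beta)\le\beta$, and thus
$\sum_Iw_I|I|\Psi(y_I)e^{-2A_I}\le2\beta$. The first assertion follows, because
$y_I\le4y_{I^+}$, $A_I\ge A_{I^+}$, and $I\mapsto I^+$ is at most seven-to-one.

For the second, insert $\lambda_I-1=(r_I-1)+a_I$ in \eqref{wI} to get
\[
 w_I\sigma(Q_I)e^{-2A_I}\le(R_I-R_{\hat I})\sigma(Q_I)+a_IR_Ib_Ie^{-A_I}.
\]
The last terms are summed by \eqref{gain}. For the others, together with the
term $I=\T$, we have
\begin{multline*}
 \sigma(\cD)+\sum_{2^{-N}\le|I|<1}(R_I-R_{\hat I})\sigma(Q_I)\\
 =\sum_{|I|>2^{-N}}R_I\sigma(E_I)+\sum_{|I|=2^{-N}}R_I\sigma(Q_I)\le\beta
\end{multline*}
for every $N$, by \eqref{flow}.
\end{proof}

\begin{proposition}\label{upper}
Let $\Theta$ be inner and $\beta=\beta_\mu(\sigma_\Theta)<\infty$. There is a
scalar outer function $\varphi$ with $|\varphi|\le1$,
$\varphi(0)\ge e^{-2\beta}$ and
\[
 \int D_\zeta(\varphi\Theta)\,d\mu(\zeta)\lesssim\beta .
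\]
\end{proposition}

\begin{proof}
We use the notation above with $\sigma=\sigma_\Theta$.

\emph{Step 1: the function $\varphi$.} Let $d$ be normalized arc distance on
$\T$, and put $\chi_I=\max(0,1-d(\cdot,I)/|I|)$. Define
\[
 \alpha_k=2\sum_{|I|=2^{-k}}a_I\chi_I,\qquad
 u_n=\sum_{k\le n}\alpha_k,\qquad u=\lim_nu_n .
\]
By \eqref{mass}, $\int u\,dm\le4\beta$. Let $\varphi$ be the outer function with
$|\varphi|^2=e^{-u}$ on $\T$ and $\varphi(0)>0$. Only the last assertion needs
proof.

We have $0\le\alpha_k\le24$, and $\alpha_k$ has Lipschitz constant
$\lesssim2^k$. Hence
\begin{equation}\label{osc}
 |u_n(\eta)-u_n(\xi)|\lesssim\log\big(2+2^nd(\eta,\xi)\big).
\end{equation}
Let $|I|=2^{-n}$. Since $u_n\ge2A_I$ on $I$, it follows that
\begin{equation}\label{near}
 e^{-u_n(\eta)}\lesssim e^{-2A_I}\qquad\text{if }d(\eta,I)\le2|I| .
\end{equation}
For $\xi\in I$, the Poisson integral of $\log(2+2^nd(\cdot,\xi))$ is bounded on
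$Q_I^*\cap\D$ by an absolute constant. So \eqref{osc} also gives
\begin{equation}\label{inside}
 |\varphi(\zeta)|^2\le e^{-P[u_n](\zeta)}\lesssim e^{-2A_I}
 \qquad(\zeta\in Q_I^*\cap\D).
\end{equation}

Let $\mu'$ be the image of $\mu$ under $\zeta\mapsto r\zeta$, where $0<r<1$. It
is carried by $\D$, and $\mu'(Q_I^*)\le w_I|I|^2$ for all $I$. By Lemma
\ref{basic}(b), (d) and Fatou's lemma, it suffices to bound the integrals of
$|\varphi(\zeta)|^2D_\zeta(\Theta)$ and $D_\zeta(\varphi)$ with respect to
$\mu'$. For the first, Lemma \ref{three}(c), \eqref{geom}, \eqref{inside} and
Lemma \ref{sums} give
\[
 \int|\varphi(\zeta)|^2D_\zeta(\Theta)\,d\mu'
 \lesssim\sum_Iw_I\sigma(Q_I)e^{-2A_I}\lesssim\beta .
\]

\emph{Step 2: splitting $D_\zeta(\varphi)$.} Let $\zeta=|\zeta|\xi\in\D$ with
$\xi\in\T$, and define $N=N(\zeta)$ by $2^{-N-1}<1-|\zeta|\le2^{-N}$. Lemma
\ref{three}(b) with $c=e^{-u_N(\xi)}$ gives
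\begin{equation}\label{split}
 D_\zeta(\varphi)\lesssim\sum_{n=0}^N4^n\int_{d(\eta,\xi)\le2^{-n}}
 K\big(e^{-u(\eta)},e^{-u_N(\xi)}\big)\,dm(\eta).
\end{equation}
Directly from the definition,
\[
 K(e^{-s},e^{-s'})\le
 \begin{cases}
 e^{-s'}\Psi(s-s'),&s\ge s',\\
 e^{-s}\min(1,s'-s)^2,&s\le s'.
 \end{cases}
\]
In the $n$th integral, $|u_n(\eta)-u_n(\xi)|\lesssim1$ by \eqref{osc}. Also
$u(\eta)\ge u_n(\eta)$ and $u_N(\xi)\ge u_n(\xi)$. So the integrand is at most a
constant times
\begin{multline*}
 e^{-u_n(\eta)}\Psi\big(u(\eta)-u_n(\eta)\big)
 +e^{-u_n(\xi)}\min\big(1,u_N(\xi)-u_n(\xi)\big)^2\\
 +e^{-u_n(\xi)}|u_n(\eta)-u_n(\xi)|^2 .
\end{multline*}
Let $S_1(\zeta)$, $S_2(\zeta)$ and $S_3(\zeta)$ be the contributions of these
three terms to \eqref{split}.

\emph{Step 3: the terms $S_2$ and $S_3$.} Let $p_k$ be the sum of $a_I$ over the
arcs with $|I|=2^{-k}$ and $d(\xi,I)\le2|I|$, and put $q_k=e^{-u_k(\xi)/2}p_k$.
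Since $\alpha_k(\xi)\le\min(24,2p_k)$,
\[
 e^{-u_n(\xi)/2}\min\big(1,u_N(\xi)-u_n(\xi)\big)
 \lesssim e^{-u_n(\xi)/2}-e^{-u_N(\xi)/2}\lesssim\sum_{n<k\le N}q_k .
\]
For $d(\eta,\xi)\le2^{-n}$, the Lipschitz bound for $\chi_I$ gives
\[
 e^{-u_n(\xi)/2}|u_n(\eta)-u_n(\xi)|\lesssim\sum_{k\le n}2^{k-n}q_k .
\]
By the Cauchy--Schwarz inequality,
\[
 S_2+S_3\lesssim\sum_{n\le N}2^n\Big(\sum_{n<k\le N}2^{(k-n)/2}q_k^2
 +\sum_{k\le n}2^{3(k-n)/2}q_k^2\Big)\lesssim\sum_{k\le N}2^kq_k^2 .
\]
If $I$ occurs in $p_k$ and $k\le N$, then $\zeta\in Q_{I^+}^*$. Moreover
$a_I^2\le16\Psi(y_I)$. Thus \eqref{near} and Lemma \ref{sums} yield
\[
 \int(S_2+S_3)\,d\mu'\lesssim\sum_Iw_{I^+}|I|\Psi(y_I)e^{-2A_I}\lesssim\beta .
\]

\emph{Step 4: the term $S_1$.} Wherever $u$ is finite,
\[
 e^{-u_n}\Psi(u-u_n)\approx\int_{u_n}^ue^{-s}(u-s)\,ds
 \le\sum_{k>n}\alpha_ke^{-u_{k-1}}(u-u_{k-1}).
\]
Fix $\eta$ and $n$, and let $I\ni\eta$ have length $2^{-n}$. The points $\zeta$
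with $N(\zeta)\ge n$ and $d(\eta,\xi)\le2^{-n}$ lie in $Q_I^*$, and
$4^n\mu'(Q_I^*)\le w_I$. Summing over $n<k$, we get
\begin{equation}\label{S1}
 \int S_1\,d\mu'\lesssim\sum_{k\ge1}\sum_{|J|=2^{-k}}W_J
 \int_J\alpha_ke^{-u_{k-1}}(u-u_{k-1})\,dm .
\end{equation}
Given $J$, choose $L\sim J$ with $y_L$ largest. On $J$ we have
$\alpha_k\le2\sum_{I\sim J}a_I$, and $e^{-u_{k-1}}\lesssim e^{-2A_L}$ by
\eqref{near}. Only subarcs of the arcs $I\sim J$ contribute to $u-u_{k-1}$ on
$J$, so \eqref{mass} gives
\[
 \int_J(u-u_{k-1})\,dm\le4\sum_{I\sim J}(|I|a_I+b_I)\lesssim|L|\,y_L .
\]
Let $I\sim J$. Then $Q_J^*\subseteq Q_{\hat I}^*$, so $w_J\le4w_{\hat I}$.
Applying this also to the ancestors of $I$ and $J$ shows that
$W_J\le5W_{\hat I}$. Similarly $Q_I^*\subseteq Q_{L^+}^*$, so
$w_I\le16w_{L^+}$. Therefore
\[
 W_Ja_I\le5w_I\frac{y_I}{1+y_I}\lesssim w_{L^+}\frac{y_L}{1+y_L}.
\]
The term of \eqref{S1} indexed by $J$ is thus
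$\lesssim w_{L^+}|L|\Psi(y_L)e^{-2A_L}$. Each $L$ is chosen at most three times,
and Lemma \ref{sums} finishes the proof.
\end{proof}

\begin{theorem}\label{inner}
Let $\Theta$ be inner. There is a nonzero $\varphi\in H^2$ with
$\|\varphi\Theta\|<\infty$ if and only if $\beta_\mu(\sigma_\Theta)<\infty$. If
$\Theta(0)\ne0$, then
\[
 \inf_{\varphi\in H^2,\ \varphi(0)\ne0}
 \log\frac{\|\varphi\Theta\|}{|\varphi(0)\Theta(0)|}
 \ \approx\ \log\frac1{|\Theta(0)|}+\beta_\mu(\sigma_\Theta).
\]
\end{theorem}

\begin{proof}
Necessity and the lower bound follow from Proposition \ref{lower}, since
$\sigma_{\varphi\Theta}\ge\sigma_\Theta$ and
$\|\varphi\Theta\|\ge|\varphi(0)|$. The function of Proposition \ref{upper}
satisfies $\|\varphi\Theta\|^2\le1+C\beta$, which gives the rest.
\end{proof}

\begin{corollary}\label{zeros}
A scalar inner function $\theta$ is the inner factor of a function in $\Dm$ if
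and only if $\beta_\mu(\sigma_\theta)<\infty$. A sequence $(z_j)$ is the zero
sequence of a nonzero function in $\Dm$ if and only if
$\beta_\mu\big(\sum_j(1-|z_j|^2)\delta_{z_j}\big)<\infty$.
\end{corollary}

\begin{proof}
Combine Propositions \ref{lower} and \ref{upper}, recalling that $\varphi$ is
outer.
\end{proof}

To illustrate how the recursion is used, we settle for general $\mu$ a problem
that Guillot \cite{G} treated for sums of point masses on $\T$.

\begin{corollary}
Let $V(\eta)=\int|\eta-\zeta|^{-2}\,d\mu(\zeta)$. Every Blaschke sequence is a
zero sequence for $\Dm$ if and only if $\int_\T\log(1+V)\,dm<\infty$.
\end{corollary}

\begin{proof}
By \eqref{geom}, $1+V(\eta)\approx\sup_{I\ni\eta}W_I$. So the integral is finite
exactly when $\sum|I|\log\lambda_I$ converges, that is, when
$\Lambda=\sum|I|(\lambda_I-1)<\infty$. At stage $N$, \eqref{rec} gives
\[
 b_\T=\sigma(\cD)+\sum_{2^{-N}\le|I|<1}(\lambda_I-1)\frac{|I|\,b_I}{|I|+b_I}.
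\]
Hence $\beta_\mu(\sigma)\le\sigma(\cD)+\Lambda$, which proves sufficiency.

If $\Lambda=\infty$, choose $N_k$ so that the arcs of length at least $2^{-N_k}$
contribute at least $4^k$ to $\Lambda$. For each $k\ge1$ and each $I$ of length
$2^{-N_k}$, take a point $z\in Q_I$ with $1-|z|^2=2^{-k}|I|$. These points form a
Blaschke sequence. At stage $N_k$ we have $b_I\ge2^{-k}|I|$ for all $I$, so
$b_\T\ge2^{k-1}$.
\end{proof}

\section{The Characteristic}\label{secd}

Suppose $h=f/g$ with $f,g\in H^2$. The Riesz measure of $\log|(g,f)|$ is
$|h'|^2(1+|h|^2)^{-2}dA$ plus the counting measure of the common zeros. Hence
\begin{equation}\label{dom}
 \sigma_{(g,f)}\ge\kappa_h .
\end{equation}
If $f$ and $g$ have no common inner factor, equality holds. Indeed, by
\eqref{riesz} the singular inner function with measure $\nu'/2$ divides both, so
$\nu'=0$. In this case let $\Theta_h$ be the inner factor of $(g,f)$; thus
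$\sigma_{\Theta_h}=\kappa_h$. If $h\in N^+(0)$, then $g$ is outer and we may take
\[
 \Theta_h=(1,h)/U_h,
\]
where $U_h$ is outer, $U_h(0)>0$ and $|U_h|^2=1+|h|^2$ on $\T$.

\begin{lemma}\label{approx}
Let $h$ be meromorphic, and suppose $T_\mu(\eps_nh)\to0$ for some positive
$\eps_n\to0$. Then $h\in N^+(0)$, and for large $n$ there are $\psi_n\in\Dm$ with
\[
 |\psi_n|\le1,\qquad|\psi_nh|\le1/\eps_n,\qquad\psi_nh\in\Dm,\qquad
 \|\psi_n-1\|\to0 .
\]
\end{lemma}

\begin{proof}
The mass of $\kappa_{\eps_nh}$ tends to $0$. In particular $h\in N(0)$, so
$\Theta_n=\Theta_{\eps_nh}$ is defined; write $\Theta_n=\theta_n(1,\eps_nh)$.
There is no pole at $0$, for otherwise the spherical area of the image of
$\{|z|<1/2\}$ under $\eps_nh$ would stay bounded below. Therefore
\[
 \log\frac1{|\Theta_n(0)|^2}
 =\int_\D\log\frac1{|z|^2}\,\frac{\eps_n^2|h'|^2}{(1+\eps_n^2|h|^2)^2}\,dA\to0,
\]
since $h'$ is bounded near $0$ and $\kappa_{\eps_nh}$ controls the rest of the
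integral. So $|\theta_n(0)|\to1$. The functions $\theta_n$ are bounded by $1$ and
share one inner factor, which must then be constant. Thus $h\in N^+(0)$, and we
take $\theta_n=1/U_{\eps_nh}$.

Let $\varphi_n$ be given by Proposition \ref{upper} for $\Theta_n$, and put
$\psi_n=\varphi_n\theta_n$. Then $\psi_n(0)\to1$ and
$\|\psi_n\|^2+\eps_n^2\|\psi_nh\|^2\le1+o(1)$. Consequently
$\|\psi_n-1\|^2=\|\psi_n\|^2-2\psi_n(0)+1\to0$.
\end{proof}

\begin{theorem}\label{main}
Let $h$ be meromorphic in $\D$, and let $0\not\equiv f\in\Dm$.
\begin{enumerate}[label=\normalfont{(\alph*)}]
\item $h\in N(\mu)$ if and only if $T_\mu(h)<\infty$.
\item $h\in N^+(\mu)$ if and only if $T_\mu(\eps h)\to0$ as $\eps\to0$.
\item $f$ is cyclic if and only if $T_\mu(f/\eps)\to0$ as $\eps\to0$.
\end{enumerate}
In {\rm(b)} and {\rm(c)}, convergence along one sequence suffices.
\end{theorem}

\begin{proof}
(a) Necessity follows from \eqref{dom} and Proposition \ref{lower}. If
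$T_\mu(h)<\infty$, then $h\in N(0)$, and Proposition \ref{upper} applies to
$\Theta_h$. The two components of $\varphi\Theta_h$ lie in $\Dm$ and have
quotient $h$.

(b) Suppose $g$ is cyclic and $gh\in\Dm$. Let $p$ be a polynomial with
$\|pg-1\|<1$. Applying \eqref{dom} and Proposition \ref{lower} to
$(pg,\eps pgh)$, we find
\[
 \limsup_{\eps\to0}T_\mu(\eps h)\lesssim\log\frac{\|pg\|^2}{|p(0)g(0)|^2}.
\]
The right side tends to $0$ as $pg\to1$.

Conversely, take $\psi_n$ from Lemma \ref{approx}. Choose $c_n>0$ so small that
the $\ell^2$-valued functions $F=(c_n\psi_n)$ and $hF$ have finite norm. Write
$F=g\,\Xi$ with $g$ scalar outer and $\Xi$ inner. The function $gh$ lies in
$N^+(0)$ and has square integrable boundary values, so $gh\in H^2$. Lemma
\ref{basic}(d) now shows that $g,gh\in\Dm$. As $|\psi_n|\le|g|/c_n$, Lemma
\ref{compare} gives $\psi_n\in[g]$. Hence $1\in[g]$, and $g$ is cyclic.

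(c) Since $\kappa_{1/h}=\kappa_h$, we have $T_\mu(f/\eps)=T_\mu(\eps/f)$. If $f$
is cyclic, this tends to $0$ by (b). Conversely, Lemma \ref{approx} for $h=1/f$
yields $\psi_n\to1$ with $|\psi_n|\le|f|/\eps_n$, so $1\in[f]$ by Lemma
\ref{compare}.
\end{proof}

Invariant subspaces of $\Dm$ are singly generated, and their study reduces to
the case of an outer generator \cite{RS2,A}. The next theorem describes how
these subspaces are ordered.

\begin{theorem}\label{lattice}
Let $f,g\in\Dm$ be outer, with $g$ scaled so that $\int|g|^2d\mu\le1$. Then
$g\in[f]$ if and only if $T_{|g|^2\mu}(\eps g/f)\to0$ as $\eps\to0$.
\end{theorem}

\begin{proof}
Let $h=g/f$. If the limit is $0$, apply Lemma \ref{approx} with the measure
$|g|^2\mu$. By Lemma \ref{basic}(c),
\[
 D_\zeta(\psi_ng)\le2D_\zeta(g)+2|g(\zeta)|^2D_\zeta(\psi_n).
\]
So $\psi_ng$ is bounded in $\Dm$ and tends weakly to $g$. It lies in $[f]$ by
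Lemma \ref{compare}, and hence so does $g$.

For the converse we use the following observation. Suppose $V_n\in H^2$ tends
pointwise to $V\in\Dm$, the $\Xi_n$ are inner, and $\|V_n\Xi_n\|\to\|V\|$. By
Lemma \ref{basic}(d), $V_n\to V$ weakly and $\limsup\|V_n\|\le\|V\|$. Hence
\begin{equation}\label{obs}
 \|V_n-V\|\to0\qquad\text{and}\qquad
 \int|V_n(\zeta)|^2D_\zeta(\Xi_n)\,d\mu\to0 .
\end{equation}

Assume $g\in[f]$. For a polynomial $p$, the observation applies as $\eps\to0$ to
$(pf,\eps pg)=(pfU_{\eps h})\Theta_{\eps h}$, with $V=pf$. We can therefore choose
polynomials $p_n$ and $\eps_n\to0$ so that $k_n=p_nfU_{\eps_nh}$ and
$\Theta_n=\Theta_{\eps_nh}$ satisfy
\[
 \|k_n-g\|\to0,\qquad\int|k_n(\zeta)|^2D_\zeta(\Theta_n)\,d\mu\to0 .
\]
Write $(k_n,g-k_n)=V_n\Xi_n$, with $\Xi_n$ inner, $V_n$ outer and
$V_n(0)/g(0)>0$. Then $|g|\le\sqrt2|V_n|$ and $|V_n|\to|g|$ in $L^2(m)$. So
$\log|V_n|\to\log|g|$ in $L^1(m)$, and $V_n\to g$ pointwise. Thus \eqref{obs}
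holds with $V=g$.

The first component $\varphi_n=k_n/V_n$ of $\Xi_n$ satisfies $|\varphi_n|\le1$,
$\varphi_n(0)\to1$ and $|\varphi_ng|\le\sqrt2|k_n|$. By Lemma \ref{basic}(d),
\[
 \int|g|^2D_\zeta(\varphi_n\Theta_n)\,d\mu
 \le2\int|V_n|^2D_\zeta(\Xi_n)\,d\mu+2\int|k_n|^2D_\zeta(\Theta_n)\,d\mu\to0 .
\]
Also $|\varphi_n\Theta_n|\le1$ and $|\varphi_n(0)\Theta_n(0)|\to1$. Proposition
\ref{lower} for the measure $|g|^2\mu$ gives $T_{|g|^2\mu}(\eps_nh)\to0$. The full
limit follows from Theorem \ref{main}(b).
\end{proof}

We end by returning to the $\cH^p$ scale. The norm of $h$ in $\cH^1$ is the
infimum of $\sum\|f_n\|\|g_n\|$ over all representations $h=\sum f_ng_n$, and is
infinite if there is none.

\begin{theorem}\label{weak}
For every $h$ analytic in $\D$,
\[
 \|h\|_{\cH^1}\approx|h(0)|+\int_0^\infty T_\mu(h/t)\,dt .
\]
\end{theorem}

\begin{proof}
Both sides are homogeneous. Suppose first that the right side is $1$. Since
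$T_\mu\ge T_0$ and
\[
 \int_0^\infty T_0(h/t)\,dt=\frac\pi4\int_\D\frac{|h'|^2}{|h|}(1-|z|^2)\,dA,
\]
the Hardy--Stein estimate gives $\|h\|_{H^1}\lesssim1$. As
$\int_0^\infty\log(1+a^2/t^2)\,dt=\pi a$, the function
\[
 \gamma(t)=T_\mu(h/t)+\int_\T\log(1+|h/t|^2)\,dm
\]
has integral $\lesssim1$. For $n\ge0$ choose $t_n\in[2^n,2^{n+1}]$ so that
$\gamma_n=\gamma(t_n)$ satisfies $\sum2^n\gamma_n\lesssim1$. Let $\varphi_n$ come
from Proposition \ref{upper} for $\Theta_{h/t_n}$, and put
$\psi_n=\varphi_n/U_{h/t_n}$. Then $\psi_n(0)\ge1-2\gamma_n$, so
\[
 \|\psi_n-1\|^2+t_n^{-2}\|\psi_nh\|^2
 =\|\varphi_n\Theta_{h/t_n}\|^2-2\psi_n(0)+1\lesssim\gamma_n .
\]
The representation
\[
 h=\psi_0\cdot\psi_0h+\sum_{n\ge0}(\psi_{n+1}-\psi_n)\cdot(\psi_{n+1}+\psi_n)h
\]
now shows that
$\|h\|_{\cH^1}\lesssim1+\sum2^n(\gamma_n+\gamma_{n+1})\lesssim1$.

Conversely, let $h=\sum f_ng_n$ with $\|f_n\|=\|g_n\|$, and let
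$F=(f_1,g_1,f_2,g_2,\dots)$ have finite norm. Since $|h|\le|F|^2$, it is enough to
bound the integral by a multiple of $\|F\|^2$. Let $\psi_t$ be outer with
$|\psi_t|^{-2}=1+|F|^4/t^2$ on $\T$, and put $F_t=\psi_t\Theta_{h/t}$. As
$|F_t|\le1$, Proposition \ref{lower} gives
\[
 T_\mu(h/t)\lesssim\log|F_t(0)|^{-2}+\int D_\zeta(F_t)\,d\mu .
\]
The first term has integral at most $2\pi\|F\|_{H^2}^2$. It remains to prove that
\begin{equation}\label{last}
 \int_0^\infty D_\zeta(F_t)\,dt\lesssim D_\zeta(F).
\end{equation}
By Lemma \ref{basic}(b) and Fatou's lemma, we may assume that $\zeta\in\D$ and
$b=|F(\zeta)|^2>0$.

Put $c=t^2/(t^2+b^2)$. Jensen's inequality gives $|\psi_t(\zeta)|^2\le c$. Use
Lemma \ref{basic}(d), Lemma \ref{three}(b) and $1-x\le\log(1/x)$ to see that
$(1-|\zeta|^2)D_\zeta(F_t)$ is at most
\[
 P[K(|\psi_t|^2,c)](\zeta)
 +c\Big(P[\log(1+|h/t|^2)](\zeta)-\log(1+|h(\zeta)/t|^2)\Big).
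\]
For $z\in\mathbb C$ we have
\[
 \int_0^\infty\frac{t^2}{t^2+b^2}\log\Big(1+\frac{|z|^2}{t^2}\Big)dt
 =\pi\Gamma(z),\qquad\Gamma(z)=|z|-b\log\Big(1+\frac{|z|}b\Big).
\]
Let $\Omega(z,z')=\Gamma(z)-\Gamma(z')-\nabla\Gamma(z')\cdot(z-z')$. The radial
derivative of $\Gamma$ at $b$ is $1/2$, and on $\T$ we have
$\int_0^\infty(|\psi_t|^2-c)\,dt=\frac\pi2(b-|F|^2)$. Also $P[h]=h$. So
integration in $t$ gives
\[
 (1-|\zeta|^2)\int_0^\infty D_\zeta(F_t)\,dt
 \le\pi P\big[\Omega(|F|^2,b)+\Omega(h,h(\zeta))\big](\zeta).
\]
The gradient of $\Gamma$ has norm at most $1$, and its Hessian has norm at most
$1/b$. Hence $\Omega(z,z')\le\min(2|z-z'|,|z-z'|^2/b)$. With
$\delta=|F-F(\zeta)|$, both $|F|^2-b$ and $h-h(\zeta)$ have modulus at most
$2\sqrt b\,\delta+\delta^2$. Considering $\delta\le\sqrt b$ and $\delta>\sqrt b$
separately, we see that both $\Omega$ terms are $\lesssim\delta^2$. Since
$P[\delta^2](\zeta)=(1-|\zeta|^2)D_\zeta(F)$, this proves \eqref{last}.
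\end{proof}

Theorems \ref{main} and \ref{weak} show that $\cH^1\subseteq N^+(\mu)$. For
$1\le p\le2$ we have $\Dm\subseteq\cH^p\subseteq\cH^1$ by \cite{Hp}, so Corollary
\ref{zeros} also describes the zero sequences of these spaces.

\section{Questions}\label{sece}

\begin{question}
For $0<p<2$, consider the quantity
\[
 |h(0)|^p+\int_0^\infty T_\mu(h/t)\,t^{p-1}\,dt .
\]
When $\mu=0$ it is comparable to $\|h\|_{H^p}^p$, by the Hardy--Stein estimate.
Is it comparable to $\|h\|_{\cH^p}^p$ for all $\mu$ when $1<p<2$? If so, it is a
natural definition of $\cH^p$ for $p<1$.
\end{question}

\begin{question}
Our proofs depend on inner-outer factorization. Is there a characteristic for
the quotients of multipliers of the Drury--Arveson space?
\end{question}

\end{document}
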